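\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\pH}{{}^{p}\mathcal{H}}
\newcommand{\BPS}{\mathcal{BPS}}
\newcommand{\Chow}{\mathrm{Chow}}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Deformation invariance of refined GV invariants]{Deformation invariance of refined Gopakumar--Vafa invariants via rescaled nearby cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

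\begin{abstract}
We prove that the Gopakumar--Vafa invariants of Maulik and Toda are deformation invariant for all projective Calabi--Yau threefolds and all curve classes, the orientation being carried along the deformation. The same holds for their refinement by two spins, once the sheaf of vanishing cycles is twisted by the generic rank one local system on the intermediate Jacobian. Strictly semistable sheaves are allowed. For local nef surfaces no twist is needed.
\end{abstract}
\maketitle

\section{Introduction}
A Calabi--Yau threefold is a smooth complex threefold $X$ with a nowhere vanishing holomorphic $3$-form $\Omega$.\footnote{When $X$ is projective we also require $H^1(X,\mathcal{O}_X)=0$.}
Gopakumar and Vafa \cite{GV} predicted that its Gromov--Witten (GW) invariants are governed by spaces of BPS states graded by two spins. The graded dimensions are the refined Gopakumar--Vafa (GV) invariants. An alternating sum over one spin gives the integers $n^g_\beta$.

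Deformation invariance is one of the main tools for computing GW invariants. Konishi and Minabe \cite{KM} proved it for local surfaces with nef anticanonical divisor, and so obtained all the numbers $n^g_\beta$ of a cubic surface from a toric degeneration. We ask whether the BPS spaces themselves have this property.

Building on \cite{HST,KL}, Maulik and Toda \cite{MT} defined GV invariants from the spaces
\begin{equation}\label{eq:intro}
H^j\big(\Chow_\beta(X),\ \pH^i(R\pi_*\phi)\big).
\end{equation}
Here $\phi$ is the perverse sheaf of vanishing cycles on a moduli space of one-dimensional sheaves, and $\pi$ is the Hilbert--Chow map. They showed that the earlier definitions are not deformation invariant. For their own definition they left the question open, remarking that they saw no mechanism for it in general \cite[\S1]{MT}. Motivated by this question, de Cataldo and Maulik \cite{dCM} proved that the perverse filtration of the Hitchin fibration is locally constant. For local del Pezzo surfaces, the comparison with stable pairs is the subject of the recent work \cite{Zhao}.

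For the refined invariants there is a known obstacle. A surface ruled over a curve of genus $g\geq2$ can deform to $2g-2$ isolated rational curves, and then the dimensions of \eqref{eq:intro} jump. This is a basic difficulty in refining the topological string on compact threefolds \cite{HKK,HKKW}.

Our aim is to settle the question of Maulik and Toda and to remove this obstacle. We tensor $\phi$ with the generic rank one local system on the intermediate Jacobian, pulled back by the Abel--Jacobi map. We prove that \emph{the dimension of each space \eqref{eq:intro} is then deformation invariant} (Theorem \ref{thm:main}). Nothing is assumed about the singularities of the moduli spaces or of the curves, and the coefficient field is arbitrary. The theorem also covers the BPS cohomology of semistable sheaves of any positive dimension, and stable pairs.

The twist does not change Euler characteristics, so the Maulik--Toda invariants are deformation invariant. It is trivial on a very general threefold, so the untwisted refined invariants of a very general member of a complete family can be computed on any special member (Corollary \ref{cor:main}). For local nef surfaces we obtain the refined form of the theorem of \cite{KM}, with no twist (Corollary \ref{cor:nef}). We do not prove that the Maulik--Toda invariants agree with those of GW theory.

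The idea is as follows. Locally the moduli spaces are the critical loci of a family of functions $f(\cdot,t)$. We join the vanishing cycles at $t=0$ to the limit of those at $t\ne0$ by a finite chain of perverse sheaves, built from the functions $(f-c(t))/t^r$. Consecutive members of the chain are in general not isomorphic. However, they are the images of one perverse sheaf on an affine line bundle under two $t$-exact functors, and this forces them to have the same numerical invariants.

Several ingredients have earlier sources. Generic local systems play a similar role in generic vanishing theory \cite{GL,BSS} and in Morse--Novikov theory for holomorphic one-forms \cite{KoS}. Our chain is a topological analogue of Deligne's irregular nearby cycles (see \cite{Sabbah}). Lemma \ref{lem:slopes} is a variant of known criteria for commuting nearby cycles \cite{Maisonobe,Nadler}. Relative d-critical structures were studied in \cite{KKPS} in the exact case, which is the case $e=0$ of Definition \ref{def:family}.

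In Section \ref{sec:families} we state a general invariance theorem for families of d-critical loci. Section \ref{sec:bundles} introduces the two functors, and Section \ref{sec:local} contains the local analysis. The general theorem is proved in Section \ref{sec:proof} and applied to Calabi--Yau threefolds in Section \ref{sec:GV}. Appendix \ref{sec:app} verifies its hypotheses for moduli spaces.

\section{Families of d-critical loci}\label{sec:families}
Fix a coefficient field $\Bbbk$. We use the analytic topology, and a dg enhancement so that the fiber $\fib=\mathrm{cone}[-1]$ is functorial. The vanishing cycle functor is $\phi_gF=(R\Gamma_{\{\re g\geq0\}}F)|_{g=0}$. It is exact for the perverse $t$-structure.

Let $\Delta$ be a disc with coordinate $t$, which we shrink freely, and let $\Lambda=\C\{t\}$. For a complex $F$ on a space over $\Delta$, the nearby cycle complex $\psi F$ is the restriction to $t=0$ of the direct image of $F|_{t>0}$. Put $W=\PP^n\times\Delta$. We write $\partial f$ for the differential along the first factor, and $(\partial f)$ for the ideal generated by its coefficients.

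\begin{definition}\label{def:family}
A \emph{d-critical family} is a closed analytic subspace $M\subset W$, with ideal $I$ and central fiber $M_0\neq\PP^n$, together with the following data: holomorphic functions $f_\lambda$ on finitely many open sets $W_\lambda\subset W$ covering $M_0$, and a \v{C}ech cocycle $(e_{\lambda\mu})$ on $M_0$ with values in the constant sheaf $t\Lambda$. We require that $f_\lambda$ vanishes at the points of $M_0$, and that along $M_0$
\[
(\partial f_\lambda)=I,\qquad f_\lambda-f_\mu-e_{\lambda\mu}\in I^2 .
\]
The class $e\in H^1(M_0,t\Lambda)$ is the \emph{period class}.
\end{definition}

No flatness is assumed. For small $t$, the functions $f_\lambda(\cdot,t)$, minus their critical values, make $M_t$ a d-critical locus in the sense of \cite{Joyce}.

Call a germ of automorphism of $W$ \emph{admissible} if it preserves $t$ and is the identity on the analytic subspace $M$.

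\begin{lemma}\label{lem:moser}
Let $f,g$ be germs at $x\in M_0$ with $(\partial f)=(\partial g)=I$ and $f-g\in I^2$.
\begin{enumerate}
\item[(i)] There is an admissible $\Phi$ with $g\circ\Phi=f$.
\item[(ii)] If $\Phi$ is admissible and $f\circ\Phi=f$, then $\det d\Phi$ is a constant $\varepsilon=\pm1$ on $M^{\rm red}$ near $x$. For every $c\in\Lambda$, $\Phi$ acts by $\varepsilon$ on the vanishing cycles of $f-c$ and on those of $(f-c)|_{t=0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $f_s=f+s(g-f)$. Then $(\partial f_s)\subset I$. By Nakayama's lemma equality holds for all but finitely many $s\in\C$. Along a path from $0$ to $1$ avoiding these values, we can solve $\xi_s(f_s)=f-g$ with vector fields $\xi_s$ along $\PP^n$ whose coefficients lie in $I$. Their flow gives $\Phi$.

(ii) Apply \cite[Theorem 3.1]{BBDJS} on each fiber and on $W$. That theorem says that an automorphism which preserves a function and fixes its critical subspace has Jacobian $\pm1$ at the critical points, and acts by this sign on the vanishing cycles.
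\end{proof}

By (ii), the copies of $K_{W/\Delta}^{\otimes2}|_{M^{\rm red}}$ on the charts glue, by the factors $(\det d\Phi)^2$, to a line bundle $K_M$. An \emph{orientation} is a square root of $K_M$. It gives rank one local systems $\mathfrak{o}_\lambda$ on $M\cap W_\lambda$, associated with the double covers of compatible isomorphisms $K_M^{1/2}\cong K_{W/\Delta}$. In (ii), $\Phi$ acts on $\mathfrak{o}_\lambda$ by $\varepsilon$.

The perverse sheaf $\phi_{M_t}$ of \cite[Theorem 6.9]{BBDJS} is obtained by gluing the sheaves $\bigoplus_{c\in\C}\phi_{f_\lambda(\cdot,t)-c}\,\Bbbk[n]\otimes\mathfrak{o}_\lambda$ by the maps $\Phi$. Since $M_0\subset M$ is a homotopy equivalence, every orientation of $M_0$ extends uniquely to $M$. We say that it is \emph{transported} to $M_t$. If $\Bbbk$ has characteristic $2$, we put $\mathfrak{o}_\lambda=\Bbbk$ and need no orientation.

Now suppose that we are given the following.
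\begin{enumerate}
\item[(H1)] A compact complex torus $T$ with fundamental group $\Gamma$, a continuous map $a:M_0\to T$ with analytic graph, and a homomorphism $Z:\Gamma\to t\Lambda$ such that $e=Z\circ a_*$.
\item[(H2)] Holomorphic maps $M^{\rm red}=Y^0\xrightarrow{\pi_1}Y^1\to\cdots\xrightarrow{\pi_m}Y^m$ $(m\geq0)$ of spaces proper over $\Delta$, such that $a$ takes finitely many values on each fiber of $M_0\to Y^m_0$.
\end{enumerate}
If $e=0$, we may take $T$ to be a point. Let $\K$ be the fraction field of $\Bbbk[\Gamma]$, and $L$ the rank one $\K$-local system on $T$ with tautological monodromy. We also write $L$ for its pullbacks, and for the extension of $a^*L$ to $M$. Fix integers $i_1,\dots,i_m,j$. For a perverse sheaf $F$ on $M_t$, put
\[
b(F)=\dim_\K H^j\big(Y^m_t,\ \pH^{i_m}R\pi_{m*}\cdots\pH^{i_1}R\pi_{1*}(F\otimes L)\big).
\]

\begin{theorem}\label{thm:general}
For an oriented d-critical family with {\rm(H1)} and {\rm(H2)}, we have $b(\phi_{M_t})=b(\phi_{M_0})$ for all small $t$.
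\end{theorem}

The proof is given in Section \ref{sec:proof}.

\begin{remark}
The ruled surface of the introduction has the following model. The fiber $M_0$ is a curve of genus $g\ge2$ with a holomorphic one-form $\eta$ with simple zeros, and $f_\lambda$ is $t\int\eta$ plus a sum of squares. For $t\neq0$, $M_t$ consists of $2g-2$ points. The Betti numbers of $\phi_{M_0}=\Bbbk[1]$ are $1,2g,1$. With $T$ the Jacobian, those of $\phi_{M_0}\otimes L$ are $0,2g-2,0$.
\end{remark}

\section{Perverse sheaves on affine line bundles}\label{sec:bundles}
In this paper an \emph{affine line bundle} $p:\A\to S$ over an analytic space is a bundle with fiber $\C$ whose transition maps are locally constant translations of the fiber coordinate $z$. It has two compactifications: a $\PP^1$-bundle, and a closed disc bundle $\jmath:\A\to\bar\A$ with boundary $S\times S^1$. Let $D(\A)$ be the category of complexes whose extension by zero to the $\PP^1$-bundle is constructible. Let $\A^\delta$ be the covering space of $S$ formed by the leaves $z=\mathrm{const}$.

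For $N\in D(\A)$, define a complex $A(N)$ on $S$ and a complex $B(N)$ on $\A^\delta$ by
\[
A(N)=\fib\big(Rp_*N\to(R\jmath_*N)|_{S\times\{-\infty\}}\big),\qquad
B(N)|_{z=z_0}=\phi_{z-z_0}N .
\]
Over a relatively compact subset of a chart, $z$ has finitely many stratified critical values. Hence the support of $B(N)$ is finite over $S$.

We call $N$ \emph{negligible} if it is a pullback from $S$. Negligible perverse sheaves are closed under subquotients \cite[4.2.6]{BBD}. They are also closed under extensions, because $p^*$ is fully faithful on derived categories.

\begin{lemma}\label{lem:AB}
\begin{enumerate}
\item[(i)] $A$ and $B$ are $t$-exact, commute with proper direct images in $S$, and vanish on negligible complexes.
\item[(ii)] If $N$ is perverse and $A(N)=0$, then $N$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Only the $t$-exactness of $A$ needs proof. Let $N$ be perverse. The complex $\Psi=(R\jmath_*N)|_{S\times\{-\infty\}}$ is the nearby cycle complex of $1/z$, so $\Psi[-1]$ is perverse. The circle minus a point is an open interval, so there are triangles
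\[
\Psi[-1]\to A(N)\to Rp_*N,\qquad Rp_!N\to A(N)\to\Psi[-1].
\]
By Artin vanishing \cite[\S10.3]{KS}, $Rp_*N$ lies in perverse degrees $\le0$ and $Rp_!N$ in perverse degrees $\geq0$.

(ii) The assertion is local on $S$, so by (i) we may assume that $N$ is simple. Let $S'$ be the closure of the image of its support. Over a dense Zariski open subset of $S'$, a Whitney stratification of the $\PP^1$-bundle is locally trivial, and $A$ commutes with restriction to fibers. For a perverse sheaf on $\C$, the dimension of $A$ is the sum of the dimensions of the vanishing cycles. So $N$ is constant on these fibers, and is negligible over this open set. Its intermediate extension $N$ is then negligible too.
\end{proof}

For perverse $N$, let $N^\flat$ be the quotient by its largest negligible subobject, which is $p^*(\pH^{-1}Rp_*N)[1]$ by \cite[4.2.6]{BBD}. This construction is local on $S$ and does not change $A(N)$ or $B(N)$. The sheaf $N^\flat$ has no nonzero negligible subobject. Applying Lemma \ref{lem:AB} to the image of an endomorphism, we get
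\begin{equation}\label{eq:faithful}
\mathrm{End}(N^\flat)\to\mathrm{End}(A(N))\ \text{ is injective.}
\end{equation}
In particular $N^\flat$ is supported over the support of $A(N)$.

\begin{proposition}\label{prop:index}
Let $S\to T$ be a covering space of a compact complex torus, and let $N\in D(\A)$ be supported over a compact subset of $S$. Then for all $j$,
\[
\dim_\K H^j(S,A(N)\otimes L)=\dim_\K H^j(\A^\delta,B(N)\otimes L).
\]
\end{proposition}

We first compare Euler characteristics.

\begin{lemma}\label{lem:euler}
In this situation $\chi(S,A(N))=\chi(\A^\delta,B(N))$.
\end{lemma}

\begin{proof}
Let $J\subset S^1$ be the closed left half circle. Let $Q$ be a complex on $\A$, supported over a compact set, whose extension by zero to the $\PP^1$-bundle is $\mathbb{R}$-constructible. Put
\[
\alpha(Q)=\chi(\A,Q)-\chi(S\times J,R\jmath_*Q),\qquad
\beta(Q)=\int_{\A}\chi\big((R\Gamma_{\{\re z\geq\re z(y)\}}Q)_y\big)\,d\chi(y).
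\]
The integrand is a subanalytically constructible function, independent of the local choice of $z$. Both $\alpha$ and $\beta$ are additive in $Q$. For $Q=N$ they are the two sides of the lemma, and this remains true after any rotation of $z$.

Take a fine subanalytic triangulation of $S$. It suffices to prove $\alpha(Q)=\beta(Q)$ for the finitely many nonzero complexes $Q=N\otimes\Bbbk_{p^{-1}\sigma}$, where $\sigma$ is an open simplex. The bundle is trivial near $\bar\sigma$, and $z:\bar\sigma\times\C\to\C$ is proper. By proper base change and Fubini's theorem, we may replace $Q$ by the complex $G=Rz_*Q$ on $\C$.

After a general rotation, the same for all $\sigma$, $G$ is locally constant in sectors around $\pm i\infty$ and $\re z$ has finitely many stratified critical points. Then $\alpha(G)=\chi(\C,G)-\chi(\{\re z\ll0\},G)$, and $\alpha(G)=\beta(G)$ is the Morse equality for $\re z$.
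\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:index}]
For a perverse sheaf $P$ on $T$, over any field, $H^j(T,P\otimes L)=0$ for $j\neq0$ by the generic vanishing theorem \cite[Theorem 1.1]{BSS}. The perverse sheaves $A(\pH^iN)$ and $B(\pH^iN)$ have compact supports, which are finite over $T$. So their direct images to $T$ are perverse. By $t$-exactness, the two sides are therefore $\chi(A(\pH^jN))$ and $\chi(B(\pH^jN))$. These agree by Lemma \ref{lem:euler}.
\end{proof}

\section{Rescaled nearby cycles}\label{sec:local}
\subsection{}
Let $U\subset\C^n$ be a polydisc, and $h\not\equiv0$ a function holomorphic near $\bar U\times\{0\}$. For an integer $r\geq0$, let $\mathcal{G}_r$ be the sheaf $\Bbbk[n]$ on the graph $\{z=h(u,t)/t^r,\ t\neq0\}$. Define
\[
N_r(h)=\psi\,\mathcal{G}_r\in D(U\times\C),\qquad A_r(h)=A(N_r(h)),\qquad B_r(h)=\phi_zN_r(h).
\]
These are perverse sheaves, and $B_0(h)=\phi_{h(\cdot,0)}\Bbbk[n]$.

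Adding $t^rc$ $(c\in\Lambda)$ to $h$ translates $N_r(h)$ by $c(0)$. So, up to canonical isomorphism, $A_r(h)$ depends only on $h$ modulo $t^r\Lambda$, and $B_r(h)$ only on $h$ modulo $t^{r+1}\Lambda$. Moreover
\begin{equation}\label{eq:leaf}
\phi_{z-z_0}N_r(h)=B_r(h-z_0t^r).
\end{equation}

An \emph{arc} is a vector $u(t)$ of convergent Puiseux series with $u(0)\in U$. We write $h(u)$ for $h(u(t),t)$, and $\ord$ for the order in $t$.

\begin{lemma}\label{lem:arcs}
If $A_r(h)\neq0$, there is an arc with $\ord h(u)\geq r$ and $\ord\partial h(u)\geq r$. If $B_r(h)\neq0$, there is an arc for which both inequalities are strict.
\end{lemma}

\begin{proof}
By \cite[Theorem 6.3.1, Corollary 6.4.4]{KS}, every point of the microsupport of $N_r(h)$ is a limit, as $t\to0$, of covectors $\zeta(dz-t^{-r}\partial h)$ at points of the graph. If all limits have $\zeta=0$, then $N_r(h)$ is negligible \cite[Proposition 5.4.5]{KS}. So if $A_r(h)\ne0$, both $t^{-r}h$ and $t^{-r}\partial h$ converge along a sequence tending to a point of $U\times\{0\}$. If $B_r(h)\neq0$, the microsupport contains $dz$ at a point with $z=0$, and both limits can be taken to be zero. Now apply curve selection to the part $t\neq0$ of the analytic set $\{t^rz=h,\ t^r\xi=\partial h\}$.
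\end{proof}

\subsection{}
Suppose that $h(u,t)=h_0(u,t_0)$ with $t_0=t^d$ for some $d\geq1$. Take a log resolution $\mu$ of $\{t_0h_0=0\}$ which is an isomorphism over the complement. The finitely many numbers $d\cdot\ord_Eh_0/\ord_Et_0$, where $E$ runs over the components of $\mu^{-1}\{t_0=0\}$ meeting $\mu^{-1}(\bar U\times\{0\})$, form a \emph{set of slopes} of $h$. A base change $t\mapsto t^{d'}$ multiplies a set of slopes by $d'$.

\begin{lemma}\label{lem:slopes}
There are natural diagrams
\[
\text{\rm(a)}\quad B_r(h)\leftarrow C\to A_{r+1}(h),\qquad
\text{\rm(b)}\quad B_r(h)\leftarrow C'\to\psi\,\phi_h\Bbbk[n].
\]
They are local on $U$ and compatible with automorphisms over $\Delta$. Diagram {\rm(a)} is unchanged when an element of $t^{r+1}\Lambda$ is added to $h$. If a set of slopes of $h$ misses $(r,r+1)$, the arrows in {\rm(a)} are isomorphisms. If it misses $(r,\infty)$, so are those in {\rm(b)}.
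\end{lemma}

\begin{proof}
Regard $\mathcal{G}=\mathcal{G}_r$ as a sheaf on $U\times H$, where $H=\{t>0\}\times\C$. Let $\Theta$ be the real oriented blow-up of the half space $\{t\geq0\}\times\C$ at the origin. Its boundary is the union of a closed hemisphere $E$ and the real blow-up $P$ of the $z$-plane. The interior of $E$ has the coordinate $z/t$. Let $o$ be the point of the circle $E\cap P$ in the negative real direction, and $\widetilde{\mathcal{G}}$ the direct image of $\mathcal{G}$ on $U\times\Theta$. Put
\[
C=\fib\big(R\mathrm{pr}_{U*}(\widetilde{\mathcal{G}}|_{U\times E})\to\widetilde{\mathcal{G}}|_{U\times o}\big).
\]
By proper base change, the source of this arrow is $N_r(h)|_{z=0}$. On $E\setminus P$ the sheaf $\widetilde{\mathcal{G}}$ is $N_{r+1}(h)$, and on $P\setminus E$ it is $N_r(h)|_{z\neq0}$. The maps in (a) are induced by the adjunction maps from $\widetilde{\mathcal{G}}|_{U\times P}$ and $\widetilde{\mathcal{G}}|_{U\times E}$ to the direct images of these restrictions. The substitution $z\mapsto z+tc(t)$ lifts to $\Theta$, fixes $P$, and translates the interior of $E$. This gives the invariance of (a).

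Let $C'$ be the restriction to $t=z=0$ of the direct image of $R\Gamma_{\{\re z\geq0\}}\mathcal{G}$ on $U\times\{t\geq0\}\times\C$. The maps in (b) are the base change maps to $\phi_z\psi\mathcal{G}$ and $\psi\phi_z\mathcal{G}$.

Let $\mathcal{C}(\mathcal{G})$ be the cone of one of the two adjunction maps or of one of the two base change maps. It lives on $U\times V$, where $V$ is the circle $E\cap P$ or a point. We must show that it vanishes. The functor $\mathcal{C}$ makes sense with any space in place of $U$. It commutes with proper direct images in that space and kills sheaves supported on $z=0$. So we may replace $U$ by $\mu^{-1}(U\times[0,\epsilon])$, and $\mathcal{G}$ by the constant sheaf on the graph of
\[
g=(t,h/t^r):\{t>0,\ h\neq0\}\to H,
\]
extended by zero.

Fix a point $w$ of the resolution over $t_0=0$, and $v\in V$. For a small closed polydisc $D$ around $w$, put $\mathcal{G}_D=\mathcal{G}\otimes\Bbbk_{D\times H}$. The stalk of $\mathcal{C}(\mathcal{G})$ at $(w,v)$ is the limit of the groups $H^*(D\times v,\mathcal{C}(\mathcal{G}))$. The map from this group to the stalk factors through $H^*(D\times v,\mathcal{C}(\mathcal{G}_D))$, which is the cohomology of $\mathcal{C}(F_D)_v$, where $F_D$ is the direct image of $\mathcal{G}_D$ on $H$. The sheaf $F_D$ is zero on $z=0$. Hence $\mathcal{C}(F_D)=0$ as soon as $F_D$ is locally constant on the region
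\[
\text{(a)}\quad t^{r+1}\ll|h|\ll t^r,\qquad\text{respectively}\qquad\text{(b)}\quad 0<|h|\ll t^r,\quad t\ll1 .
\]

Near $w$, the functions $t_0$ and $h_0$ are units times monomials $\prod w_i^{m_i}$ and $\prod w_i^{n_i}$. If $(m_i)$ and $(n_i)$ are proportional, then $|h|$ is comparable to $t^s$ for a slope $s$. So $F_D=0$ on the region.

Otherwise we can choose coordinates in which both units are $1$. In polar coordinates, $(t_0,h_0)$ is then the product of a surjective homomorphism of compact tori and a proper linear map on a translated orthant. The linear map has convex fibers. In the coordinates $(-\log t,-\log|h|)$, its image is a translate of the cone $\tau$ spanned by the vectors $(m_i/d,n_i)$. Our region is a deep translate of the cone $\sigma$ spanned by $(1,r)$ and $(1,r+1)$, respectively by $(1,r)$ and $(0,1)$. No generator of $\tau$ lies in the interior of $\sigma$. So either $\sigma\subset\tau$, and $F_D$ is locally constant on the region, or the two cones have disjoint interiors, and $F_D$ is zero there.
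\end{proof}

\subsection{}
Now let $f$ be holomorphic near $\bar U\times\{0\}$, with $\partial f\not\equiv0$. We show that one base change is enough for all the functions $f-c$.

\begin{proposition}\label{prop:tree}
After any sufficiently divisible base change $t\mapsto t^d$, the following hold. For small $t\neq0$, the critical values of $f(\cdot,t)$ on $U$ are among $c_1(t),\dots,c_s(t)$, with distinct $c_l\in\Lambda$. For all $c\in\Lambda$ and $r\geq0$,
\begin{equation}\label{eq:step}
B_r(f-c)\cong A_{r+1}(f-c),
\end{equation}
and for all large $R$,
\begin{equation}\label{eq:last}
\bigoplus_{c\in\Lambda/t^{R+1}\Lambda}B_R(f-c)\cong\bigoplus_{l=1}^s\psi\,\phi_{f-c_l}\Bbbk[n].
\end{equation}
On nonzero terms these isomorphisms are those of Lemma \ref{lem:slopes}.
\end{proposition}

\begin{proof}
Resolve the components of $\{\partial f=0\}$ not contained in $t=0$, so that $t$ becomes locally a monomial. There $df\wedge dt=0$, so $f$ is locally a holomorphic function of a root of $t$. By compactness and a base change, this gives the $c_l$.

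For an arc put $\nu(u)=\ord\partial f(u)$. We claim that, after a base change, there are a finite set $\mathcal{F}\subset\Lambda$ containing the $c_l$ and a number $\nu_0$ with the following property.
\begin{itemize}
\item[$(*)$] For every arc with $\nu(u)>0$ there is $c'\in\mathcal{F}$ with $\ord(f(u)-c')\geq\nu(u)$. If $\nu(u)>\nu_0$, one can take $c'$ among the $c_l$.
\end{itemize}

The sets $\{u\in\bar U:|\partial f(u,t)|\leq\epsilon\}$ form a compact subanalytic family. So there is an integer $d_0$ such that each has at most $d_0$ connected components, and any two points of a component are joined in it by a path of length at most $d_0$ \cite{Teissier}. As in Yomdin's quantitative Sard theorem \cite{YC}, the image of such a set under $f(\cdot,t)$ is therefore covered by $d_0$ discs of radius $d_0\epsilon$.

For rational $\nu>0$, take the series $f(u)$ for all arcs with $\nu(u)\geq\nu$, and discard their terms of order $\geq\nu$. Call the resulting set $\mathcal{F}_\nu$. Evaluating at small $t>0$, with $\epsilon$ a constant multiple of $t^\nu$, shows that $\mathcal{F}_\nu$ has at most $d_0$ elements. It is stable under Galois conjugation of Puiseux series, so all exponents lie in $\frac1{d_0!}\Z$. After a base change, $\mathcal{F}_\nu\subset\C[t]$ for all $\nu$. The sets $\mathcal{F}_\nu$ then decrease as $\nu$ runs through an interval $(k,k+1]$ with $k\in\Z$. Hence $\bigcup_{\nu\leq\nu_0}\mathcal{F}_\nu$ is finite for every $\nu_0$.

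It remains to treat large $\nu(u)$. By the \L{}ojasiewicz inequality, there is a fixed $\kappa>0$ such that $(u(t),t)$ lies within $O(|t|^{\kappa\nu(u)})$ of $\{\partial f=0\}$. If $\kappa\nu(u)>1$, the nearest point is not on $t=0$. So $h=f-c_l$ satisfies $\ord h(u)\geq\kappa\nu(u)$ for some $l$. Choose $\nu_0$ such that $\kappa\nu_0$ exceeds $1$ and all slopes of the functions $f-c_l$, computed with $d=1$.

Suppose that $\nu(u)>\nu_0$ and $h(u)\ne0$, and lift the arc to the resolution. Since $\ord h(u)$ exceeds all slopes, at its center there is an index with $m_i=0<n_i$. In coordinates in which $t$ and $h$ are monomials, the vector field $w_i\partial/\partial w_i$ kills $t$ and multiplies $h$ by $n_i$. Hence $|h|\leq\mathrm{const}\cdot|\partial f|$ there, and $\ord h(u)\geq\nu(u)$. This proves $(*)$.

Property $(*)$ persists under base change, with $\nu_0$ rescaled. So we may assume that each $f-c'$ $(c'\in\mathcal{F})$ has a set of integer slopes. If either side of \eqref{eq:step} is nonzero, Lemma \ref{lem:arcs} and $(*)$ give $c'\in\mathcal{F}$ with $\ord(c-c')>r$. Thus $c\equiv c'$ modulo $t^{r+1}$, and Lemma \ref{lem:slopes}(a) applies.

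Finally, let $R$ exceed $\nu_0$, all these slopes, and $\ord(c_l-c_{l'})$ for $l\neq l'$. In the same way, $B_R(f-c)=0$ unless $c\equiv c_l$ modulo $t^{R+1}$ for a unique $l$. Lemma \ref{lem:slopes}(b) gives \eqref{eq:last}.
\end{proof}

\section{Proof of Theorem \ref{thm:general}}\label{sec:proof}
Refine the cover so that $W_\lambda=U_\lambda\times\Delta$ with $U_\lambda$ a polydisc, $f_\lambda$ is holomorphic near the closure, and the $e_{\lambda\mu}$ take finitely many values. A base change affects neither the hypotheses nor the conclusion. So we may assume that Proposition \ref{prop:tree} holds for every $f_\lambda$. We construct perverse sheaves $P_0,P_1,\dots$ on $M_0$ and show that, for large $R$ and small $t\neq0$,
\[
b(\phi_{M_0})=b(P_0)=b(P_1)=\dots=b(P_R)=b(\phi_{M_t}).
\]

\subsection{Construction of $P_r$}
Let $\mathcal{E}\to T$ be the principal bundle, for the discrete group $\Lambda$, defined by $Z$. By (H1), the sheets of $a^*\mathcal{E}$ over $M_0\cap U_\lambda$ can be labelled by the functions $f_\lambda-c$ $(c\in\Lambda)$, with $f_\lambda-c$ glued to $f_\mu+e_{\lambda\mu}-c$. Put
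\[
T_r=\mathcal{E}/t^r\Lambda,\qquad M^{(r)}=M_0\times_TT_r .
\]
The covering $T_{r+1}\to T_r$ has group $t^r\Lambda/t^{r+1}\Lambda=\C$. So $T_{r+1}=\A_r^\delta$ for an affine line bundle $\A_r\to T_r$. Over the sheet $f_\lambda-c$ of $M^{(r)}$, the leaf $z=z_0$ is the sheet $f_\lambda-c-z_0t^r$ of $M^{(r+1)}$.

By Lemma \ref{lem:arcs}, the sheaves $B_r(f_\lambda-c)$ and $N_{r+1}(f_\lambda-c)^\flat$ $(r\geq0)$ are supported over $M_0$. So an admissible germ $\Phi$ preserving $f_\lambda$ acts on them. We claim that it acts by its sign $\varepsilon$. For $B_0$ this is Lemma \ref{lem:moser}(ii). If it holds for all the sheaves $B_r$, it holds for $A_{r+1}$ by \eqref{eq:step}, then for $N_{r+1}^\flat$ by \eqref{eq:faithful}, and then for $B_{r+1}$ by \eqref{eq:leaf}.

Tensor these sheaves with $\mathfrak{o}_\lambda$. By Lemma \ref{lem:moser}(i), admissible germs give local isomorphisms between them on overlaps. By the claim, these isomorphisms do not depend on the choice of germs, so they satisfy the cocycle condition. We obtain perverse sheaves $\mathcal{B}_r$ on $M^{(r+1)}$ and $\mathcal{N}_{r+1}$ on $M_0\times_T\A_{r+1}$. By \eqref{eq:leaf} and the naturality of \eqref{eq:step},
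\begin{equation}\label{eq:chain}
A(\mathcal{N}_{r+1})\cong\mathcal{B}_r,\qquad B(\mathcal{N}_{r+1})\cong\mathcal{B}_{r+1}.
\end{equation}
The sheaf $\mathcal{B}_0$ is $\phi_{M_0}$, placed on the section $c(0)=0$ of $M^{(1)}$. By \eqref{eq:chain}, the support of $\mathcal{B}_{r+1}$ is finite over that of $\mathcal{B}_r$. So all these supports are compact. Let $P_r$ be the direct image of $\mathcal{B}_r$ on $M_0$. Then $P_0=\phi_{M_0}$.

\subsection{Comparison of $P_r$ and $P_{r+1}$}
Let $\hat Y^l\subset Y^l_0\times T$ be the image of the graph of $a$. It is a compact analytic space, finite over $Y_0^l$ by (H2), and $\hat Y^0\to M_0$ is a homeomorphism. Finite direct images are $t$-exact. So we may compute $b$ on the tower $\hat Y^0\to\dots\to\hat Y^m$, where $L$ comes from $T$ and can be tensored in at the end.

Apply the operations $\pH^{i_l}R\pi_{l*}$ to $\mathcal{N}_{r+1}$ along the tower $\hat Y^l\times_T\A_{r+1}$, and then take the direct image to $\A_{r+1}$. Call the result $N$. By Lemma \ref{lem:AB}(i), all these operations commute with $A$ and $B$. So \eqref{eq:chain} gives
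\[
b(P_r)=\dim_\K H^j(T_{r+1},A(N)\otimes L),\quad
b(P_{r+1})=\dim_\K H^j(T_{r+2},B(N)\otimes L).
\]
These are equal by Proposition \ref{prop:index}.

\subsection{Comparison of $P_R$ and the nearby fibers}
By Lemma \ref{lem:moser}, after shrinking $\Delta$, the complexes $\bigoplus_l\phi_{f_\lambda-c_l}\Bbbk[n]\otimes\mathfrak{o}_\lambda$ glue on $M\setminus M_0$. The result $\mathcal{P}$ has a constructible extension by zero to $M$. Take $R$ so large that the finitely many series $c_l$ from all charts, and their translates by the $e_{\lambda\mu}$, are congruent modulo $t^{R+1}$ only when they are equal. Then the isomorphisms \eqref{eq:last} agree on overlaps, and $P_R\cong\psi\mathcal{P}$.

For small $t\neq0$, the strata of a log resolution of $f_\lambda-c_l$ are smooth over $\Delta$. So vanishing cycles commute with restriction to the fiber, and $\mathcal{P}|_{M_t}\cong\phi_{M_t}$.

Now apply the operations defining $b$ to $\mathcal{P}[1]\otimes L$ over the punctured disc. They commute with the $t$-exact functor $\psi[-1]$. They also commute with the shifted restriction to a fiber over small $t\ne0$, since this fiber is transverse to all strata involved. Finally, $H^j(Y^m_0,\psi F)\cong H^j(Y^m_t,F)$ for constructible $F$, because $Y^m$ is proper over $\Delta$. Hence $b(P_R)=b(\phi_{M_t})$. \qed

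\section{Gopakumar--Vafa invariants}\label{sec:GV}
\subsection{}
Let $\mathcal{X}\to\Sigma$ be a smooth family of Calabi--Yau threefolds over a smooth affine curve, with relative volume form $\Omega$. Let $\Delta\subset\Sigma$ be a disc around a point $0$. We consider two cases.
\begin{enumerate}
\item[(P)] The family is projective. Let $\mathbf{M}$ be the derived stack of perfect complexes on the fibers without negative self-extensions. It has a relative $(-1)$-shifted symplectic form $\omega$ \cite{PTVV}.
\item[(L)] $X_t$ is the total space of $K_{S_t}$, for a smooth projective family of surfaces. Let $\mathbf{M}$ be the derived stack of compactly supported sheaves on the fibers. It is the relative $(-1)$-shifted cotangent stack of the stack of sheaves on the surfaces (see \cite{Kinjo}), and $\omega$ is its canonical exact form.
\end{enumerate}
A scheme $M$ which is smooth over the classical truncation of $\mathbf{M}$ has d-critical fibers \cite{BBBJ}. In case (P), let $\Gamma=H^3(X_0,\Z)/\text{torsion}$. The slant product with $c_2$ of the universal complex defines $\rho:H_1(M|_\Delta,\Z)\to\Gamma$.

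\begin{proposition}\label{prop:moduli}
If such an $M$ is projective over $\Sigma$, then $M|_\Delta$ is a d-critical family inducing these structures on the fibers. Its period class is zero in case {\rm(L)}. In case {\rm(P)} it is a fixed nonzero multiple of
\[
\gamma\longmapsto\int_{X_t}\rho(\gamma)\wedge\Omega_t .
\]
\end{proposition}

This is proved in Appendix \ref{sec:app}. Since the period class vanishes at $t=0$,
\begin{equation}\label{eq:period}
\int_{X_0}\rho(\gamma)\wedge\Omega_0=0 .
\end{equation}

In case (P), let $T$ be the intermediate Jacobian of $X_0$. Choose a base point $E_0$ on each connected component of $M_0$, and let $a(E)\in T$ be the Abel--Jacobi class of $c_2(E)-c_2(E_0)$. This map is continuous, is holomorphic on a resolution, and induces $\rho$ on $H_1$. Thus (H1) holds, with $Z(\gamma)$ a multiple of $\int\gamma\wedge(\Omega_t-\Omega_0)$. As $\rho$ is defined topologically, $L|_{M_t}$ is the local system defined in the same way from $X_t$.

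\subsection{}
Let $X$ be a polarized projective Calabi--Yau threefold, and $v$ the Chern character of a sheaf with positive-dimensional support. Let $p:\mathfrak{M}_v\to M_v$ be the map from the stack of Gieseker semistable sheaves to its moduli space. Orientations of $\mathfrak{M}_v$ exist \cite{JU}. Choose one, and let
\[
\BPS_v=\pH^1(Rp_*\phi_{\mathfrak{M}_v})
\]
be the BPS sheaf \cite{Toda,KK}. If all semistable sheaves are stable, it is the vanishing cycle sheaf of $M_v$. The Abel--Jacobi map, and hence $L$, descends to $M_v$. For $v=(0,0,\beta,\chi)$, let $\pi:M_v^{\rm red}\to\Chow_\beta(X)$ be the Hilbert--Chow map.

\begin{definition}
The \emph{refined GV polynomial} of $X$ is
\[
GV_{\beta,\chi}(X;x,y)=\sum_{i,j}\dim_\K H^j\big(\Chow_\beta(X),\ \pH^iR\pi_*(\BPS_v\otimes L)\big)\,x^iy^j .
\]
The same expression without $L$, with dimensions over $\Bbbk$, is denoted by $GV^{\circ}_{\beta,\chi}(X;x,y)$.
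\end{definition}

The variables $x$ and $y$ record the left and right spins. For $\Bbbk=\mathbb{Q}$, the invariants of \cite{MT} are defined by
\[
GV^\circ_{\beta,1}(X;x,-1)=\sum_{g\geq0}n^g_\beta\,(x^{1/2}+x^{-1/2})^{2g}.
\]

\begin{theorem}\label{thm:main}
Let $\mathcal{X}\to\Sigma$ be a smooth polarized family of projective Calabi--Yau threefolds. Choose any orientation of the relevant moduli space over $X_0$, and transport it to the nearby fibers. Then the following do not depend on $t$ near $0$:
\begin{enumerate}
\item[(i)] the polynomial $GV_{\beta,\chi}(X_t;x,y)$, for every $\beta$ and $\chi$;
\item[(ii)] the Betti numbers of $\BPS_v\otimes L$, for every $v$ as above;
\item[(iii)] the Betti numbers of $\phi\otimes L$ on each moduli space of stable pairs \cite{PT}.
\end{enumerate}
If $\Bbbk$ has characteristic $2$, no orientation is involved, and these numbers are invariant along every path in $\Sigma$.
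\end{theorem}

\begin{proof}
The relative space of stable pairs is projective. Since $H^1(\mathcal{O}_{X_t})=0$, it is open in the moduli space of simple complexes \cite[Theorem 2.7]{PT}. So its universal complex defines a smooth map to the truncation of $\mathbf{M}$. Proposition \ref{prop:moduli} and Theorem \ref{thm:general} with $m=0$ give (iii).

For (i) and (ii), let $Q$ be the relative moduli space of Joyce--Song stable pairs $\mathcal{O}(-k)\to E$, with $k\gg0$ \cite[\S5.4, \S12]{JS}. It is projective over the base. The forgetful map $q:Q\to\mathfrak{M}_v$ makes it an open subset of the vector bundle with fibers $H^0(E(k))$. Let $d$ be the rank of this bundle.

In each fiber, the complement of $Q$ is the union of the spaces $H^0(E'(k))$, over the proper subsheaves $E'\subset E$ with the same reduced Hilbert polynomial, including $E'=0$. These subsheaves form a bounded family. So the codimension of the complement tends to infinity with $k$, uniformly in $E$. This has two consequences. First, $q$ induces isomorphisms on $H^{\leq2}(-,\Z/2)$, so orientations of $Q_t$ and of $\mathfrak{M}_v(X_t)$ correspond. This is how we transport the latter. Second, $\phi_{Q_t}=q^*\phi_{\mathfrak{M}_v}[d]$ by \cite{BBBJ}, and the map $Rp_*\phi_{\mathfrak{M}_v}\to R(pq)_*q^*\phi_{\mathfrak{M}_v}$ is an isomorphism up to any prescribed degree once $k$ is large. Hence
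\[
\BPS_v=\pH^{1-d}R(pq)_*\phi_{Q_t}.
\]

Apply Proposition \ref{prop:moduli} and Theorem \ref{thm:general} to $Q$. The tower $Q\to M_v$ gives (ii). The tower $Q\to M_v\to\Chow_\beta$ gives (i). For the latter, (H2) holds because $c_2$ of a one-dimensional sheaf is minus its support cycle.
\end{proof}

\begin{corollary}\label{cor:main}
\begin{enumerate}
\item[(i)] The Maulik--Toda invariants $n^g_\beta$, with transported orientations, are deformation invariant.
\item[(ii)] Every coefficient of $GV_{\beta,\chi}(X)$ is at most the corresponding coefficient of $GV^\circ_{\beta,\chi}(X)$.
\item[(iii)] The two polynomials are equal if $\int_X\gamma\wedge\Omega\neq0$ for all nonzero $\gamma\in\Gamma$. This holds outside countably many hypersurfaces in the Kuranishi space of $X$.
\end{enumerate}
\end{corollary}

\begin{proof}
Replace the Chow variety by the image of $M_v$ in $\Chow_\beta\times T$, which is finite over it. There the sheaves in the two polynomials differ by a tensor product with $L$. This does not change Euler characteristics, which gives (i). Semicontinuity of cohomology on the character variety of $\Gamma$ gives (ii).

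Under the hypothesis of (iii), $\rho=0$ by \eqref{eq:period}, so $L$ is trivial. The Kuranishi space is smooth, and $\Omega$ and its first derivatives span $F^2H^3(X)$. A real class whose period vanishes identically is therefore orthogonal to $F^2\oplus\overline{F^2}=H^3(X,\C)$, and is zero.
\end{proof}

\begin{remark}
Maulik and Toda use a special class of orientations, called Calabi--Yau orientations. Our statements hold for every orientation, and we do not examine whether transport preserves this class. Finer structures on the BPS spaces, such as the monodromy of the vanishing cycles, can jump \cite{Davison}.
\end{remark}

\subsection{}
We return to the setting of \cite{KM}. A smooth projective surface $S$ is called nef if $-K_S$ is nef. Define $GV^\circ_{\beta,1}(K_S;x,y)$ as above, using stable compactly supported sheaves with $\chi=1$.

\begin{corollary}\label{cor:nef}
In a smooth projective family of nef surfaces, the untwisted polynomial $GV^\circ_{\beta,1}(K_{S_t};x,y)$, with transported orientations, is locally constant for every $\beta$ with $K_{S_t}.\beta<0$. In particular, the refined GV invariants of a local cubic surface equal those of its nef toric degeneration $S_3^0$ from \cite{KM}.
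\end{corollary}

\begin{proof}
The support of a stable sheaf is a connected compact curve. On each of its components, the tautological section is a section of a line bundle of degree $\leq0$. So it is either zero or nowhere zero. It is zero on some component because $K_S.\beta<0$, and hence on all of them.

The relative moduli space is therefore open and closed in the projective moduli space of sheaves on $\PP(K_S\oplus\mathcal{O}_S)$. It has a universal sheaf, since $\chi=1$. Apply case (L) of Proposition \ref{prop:moduli}, and Theorem \ref{thm:general} with $T$ a point and $\pi_1$ the Hilbert--Chow map.
\end{proof}

\appendix
\section{Potentials on moduli spaces}\label{sec:app}
We prove Proposition \ref{prop:moduli}. Embed $M$ in $\PP^n\times\Sigma$ with $n$ large, and let $I$ be its ideal. With relative differential forms, put
\[
DR=\big[\mathcal{O}/I^{n+2}\to\Omega^1/I^{n+1}\Omega^1\to\Omega^2/I^{n}\Omega^2\to\cdots\big].
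\]
Let $F^2DR$ be the image of $[I^2\to I\Omega^1\to\Omega^2\to\cdots]$. The derived de Rham complex of $M/\Sigma$ has a natural filtered map to $DR$. So $\omega$ gives a class in $\mathbb{H}^1(M,F^2DR)$. Represent it by a \v{C}ech cocycle $(\alpha_\lambda,g_{\lambda\mu})$, with $\alpha_\lambda\in I\Omega^1$ and $g_{\lambda\mu}\in I^2$.

\subsection*{The period class}
In case (L) the form is exact, so its image in $\mathbb{H}^1(M,DR)$ is zero. We put $e=0$.

In case (P), let $\mathbb{E}$ be the universal complex. By its construction in \cite[\S2.1, \S2.3]{PTVV}, $\omega$ is a constant multiple of the fiber integral $\int_{\mathcal{X}/\Sigma}\Omega\wedge\mathrm{ch}_2(\mathbb{E})$. Forget the Hodge filtration and pass to analytic cohomology over $\Delta$. Then $\mathrm{ch}_2(\mathbb{E})$ is the image of the topological Chern character, up to a constant. Also $[\Omega]=\sum Z_i(t)\gamma_i$, with $Z_i\in\Lambda$ and $\gamma_i\in H^3(X_0,\C)$. Fiber integration is $\Lambda$-linear and compatible with the topological one. Since $b_1(X_0)=0$, the classes $\mathrm{ch}_2$ and $-c_2$ have the same K\"unneth component of type $(1,3)$. So along $M_0$, the image of $\omega$ in $\mathbb{H}^1(DR)$ comes from the class $e\in H^1(M_0,\Lambda)$ stated in the proposition.

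In both cases, after refining the cover and with suitable signs, there are holomorphic functions $f_\lambda$ such that
\[
\partial f_\lambda\equiv\alpha_\lambda\mod I^{n+1}\Omega^1,\qquad
f_\lambda-f_\mu\equiv e_{\lambda\mu}+g_{\lambda\mu}\mod I^{n+2}.
\]
In particular $(\partial f_\lambda)\subset I$, so $f_\lambda$ is locally constant on $M_0^{\rm red}$. We subtract these constants. This changes $(e_{\lambda\mu})$ by a coboundary and makes it take values in $t\Lambda$.

\subsection*{The structure on a fiber}
Let $I_t$ be the ideal of $M_t$ in $\PP^n$. The d-critical structure of \cite{BBBJ} is locally $\hat f$ modulo $I_t^2$, where $\hat f$ is induced by the Hamiltonian of a Darboux chart. This function vanishes on $M_t^{\rm red}$, and $d\hat f$ represents $\omega_t$ in $F^2DR$, up to a universal constant which we absorb into $\omega$. So for some $g\in I_t^2$ and some constant $c$, the function $k=f_\lambda(\cdot,t)-\hat f-g-c$ vanishes on $M_t^{\rm red}$ and satisfies $dk\in I_t^{n+1}\Omega^1$. By the valuative criterion, $k$ is integral over $I_t^{n+1}$. By the Brian\c{c}on--Skoda theorem \cite{BS}, $k\in I_t^2$. Thus $f_\lambda$ induces the required structure on $M_t$.

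\subsection*{The critical ideal}
It remains to obtain $(\partial f_\lambda)=I$ near a given $x\in M_0$, by adding an element of $I^2$. Write $\mathbb{L}$ and $\mathbb{T}$ for the cotangent and tangent complexes relative to $\Sigma$. We have
\[
H^{-1}(\mathbb{L}_M|_x)=\ker\big(\partial:I/\mathfrak{m}_xI\to\Omega^1|_x\big).
\]
The map $T_xM_0\to I/\mathfrak{m}_xI$, $\xi\mapsto\alpha_\lambda(\xi)=\xi(f_\lambda)$, is contraction with the two-form underlying $\omega$. Up to sign it is therefore the composite
\[
T_xM_0\to H^0(\mathbb{T}_{\mathbf{M}}|_x)\xrightarrow{\ \sim\ }H^{-1}(\mathbb{L}_{\mathbf{M}}|_x)\to H^{-1}(\mathbb{L}_M|_x).
\]
Since $M$ is smooth over the truncation of $\mathbf{M}$, the first arrow is onto and $H^{-1}(\mathbb{L}_{M/\mathbf{M}}|_x)=0$. So the last arrow is onto as well. Thus the derivatives of $f_\lambda$ along $T_xM_0$ span the kernel above.

Choose $y_1,\dots,y_s\in I$ such that the $\partial y_i$ form a basis of the image of $I/\mathfrak{m}_xI$ in $\Omega^1|_x$. For a general constant $\theta$, the derivatives of $f_\lambda+\theta\sum y_i^2$ span $I/\mathfrak{m}_xI$. By Nakayama's lemma they generate $I$ near $x$. Finitely many such charts cover $M_0$. \qed

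\end{document}
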